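\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title[Monotonicity formulas for the superconductivity problem]
{Monotonicity formulas and the fine structure of the singular set in the superconductivity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find exact Weiss, Monneau and Almgren monotonicity formulas for the equation $\Delta u=\chi_{\{|Du|>0\}}$. They involve only $Du$, so they do not depend on the constants that $u$ takes on its patches. We use them to describe second blow-ups at singular points. We then show that the $d$-th stratum of the singular set lies locally in a $C^{1,1}$ manifold of dimension $d$, apart from a countably $(d-1)$-rectifiable set.
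\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^n$ be open, $n\ge2$. This paper concerns the singular points of distributional solutions of
\begin{equation}\label{maineq}
 \Delta u=\chi_{\{|Du|>0\}}\qquad\text{in }D.
\end{equation}
Solutions belong to $C^{1,1}_{\rm loc}(D)$ \cite{CS,PSU}. We write $\Omega=\{|Du|>0\}$, $\Lambda=\{Du=0\}$ and $\Gamma=\partial\Omega\cap D$. The components of the interior of $\Lambda$ are called patches. The solution is constant on each patch, and the constant may change from patch to patch. Caffarelli, Salazar and Shahgholian \cite{CSS} divided $\Gamma$ into regular points, near which it is a $C^1$ hypersurface, and a singular set $\Sigma$. In the plane, the structure of $\Gamma$ is described by Sakai's theorem \cite{Sakai}.

For the classical obstacle problem, the study of the singular set rests on three monotonicity formulas. Those of Weiss \cite{Weiss} and Monneau \cite{Monneau} give a short proof of Caffarelli's $C^1$ stratification \cite{Caf}. Figalli and Serra \cite{FS} discovered that Almgren's frequency is monotone for $w=u-p$, where $p$ is any nonnegative quadratic solution. They deduced that the $d$-th stratum is locally contained in a $C^{1,1}$ manifold, outside a set of anomalous points of Hausdorff dimension at most $d-1$.

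Jeon and Shahgholian \cite{JS} carried part of this theory over to the no-sign obstacle problem. They left open the points whose blow-up changes sign, and their conjecture on the top stratum depends on a frequency gap that they could not prove. They also posed the corresponding problem for \eqref{maineq} \cite[Section~1.5]{JS}. The obstruction is the following. The usual formulas need $w\Delta w\ge0$. For \eqref{maineq} and $w=u-u(x)-p(\cdot-x)$ we have
$$
 w\Delta w=\big(p(\cdot-x)-u+u(x)\big)\chi_\Lambda,
$$
which contains the unknown constants and has no sign.

Recently Chen, Feng, Li and Wang \cite{CFLW} avoided these formulas by means of a differential equation for a projection matrix, building on \cite{ASW,CFL}. They proved that at each $x\in\Sigma$ the rescalings
$$
 u_{x,r}(y)=\frac{u(x+ry)-u(x)}{r^2}
$$
converge to a single polynomial $p_x(y)=\frac12y\cdot A_xy$, and that $A_x$ is continuous on $\Sigma$. It follows that $\Sigma_d=\{x\in\Sigma:\dim\ker A_x=d\}$ is covered by countably many $C^1$ manifolds of dimension $d$.

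We show that all three formulas do exist for \eqref{maineq}, one derivative higher than usual. Let $\mathcal Q$ be the set of homogeneous quadratic polynomials with Laplacian one. Given $x\in D$ and $p\in\mathcal Q$, put
$$
 w(y)=u(x+y)-u(x)-p(y),\qquad f(y)=y\cdot Dw(y).
$$
For $0<r<\dist(x,\partial D)$ and $\kappa\in\R$ define
\begin{align*}
 E(r)&=r^{2-n}\int_{B_r}|Dw|^2,&
 H(r)&=r^{1-n}\int_{\partial B_r}f^2,\\
 Q(r)&=r^{2-n}\int_{B_r\cap(\Lambda-x)}p,&
 R_\kappa(r)&=r^{2-n}\int_{B_r}|Df-\kappa Dw|^2,\\
 W_\kappa(r)&=\frac{H-4Q-\kappa E}{r^{2\kappa}},&
 N(r)&=\frac{H-4Q}{E}.
\end{align*}
None of these quantities involves the values of $u$.

\begin{theorem}\label{formulas}
Let $u$ solve \eqref{maineq}. The functions $E$, $H$, $Q$ are locally Lipschitz, and for almost every $r$,
\begin{align}
 rW_\kappa'&=r^{-2\kappa}\big(2R_\kappa+4(\kappa-2)Q\big),\label{weiss}\\
 r\big(r^{-2\kappa}E\big)'&=2W_\kappa+4r^{-2\kappa}Q,\label{monneau}\\
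 rN'&=\frac{2R_{N(r)}+4(N-2)Q}{E}\qquad\text{where }E>0.\label{almgren}
\end{align}
In particular $W_2$ is nondecreasing. If $x\in\Sigma$, then $W_2(0+)=0$. If in addition $p\ge0$ and $E\not\equiv0$, then $E>0$, the frequency $N$ is nondecreasing, $N\ge2$, and $r^{-2\kappa}E$ is nondecreasing for every $\kappa\le N(0+)$.
\end{theorem}

Set $\Sigma^+=\{x\in\Sigma:A_x\ge0\}$ and $\Sigma_d^+=\Sigma_d\cap\Sigma^+$. Note that $\Sigma_{n-1}^+=\Sigma_{n-1}$. For $x\in\Sigma^+$, a subscript $x$ indicates the center $x$ and the choice $p=p_x$. Let
$$
 \eps_x(r)=r^{-2}E_x(r)^{1/2}=\|Du_{x,r}-Dp_x\|_{L^2(B_1)},\qquad \lambda(x)=N_x(0+),
$$
with $\lambda(x)=\infty$ if $E_x\equiv0$, that is, if $u$ is a quadratic polynomial near $x$.

\begin{theorem}\label{second}
Let $u$ solve \eqref{maineq}, let $x\in\Sigma_d$ and let $L=\ker A_x$.
\begin{enumerate}
\item If $A_x$ has a negative eigenvalue, then $\Delta u=1$ near $x$. In particular $u$ is real analytic there.
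\item If $A_x\ge0$ and $\lambda(x)<\infty$, then $(u_{x,r}-p_x)/\eps_x(r)$ is precompact in $H^1_{\rm loc}(\R^n)$ as $r\downarrow0$. Every limit $q$ is nonzero and homogeneous of degree $\lambda(x)$. For $d\le n-2$, $q$ is a harmonic polynomial. For $d=n-1$, $q$ is continuous and solves
\begin{equation}\label{thin}
 \Delta q=0\ \text{ in }\R^n\setminus L,\qquad \Delta q\le0,\quad q\Delta q=0\ \text{ in }\R^n,
\end{equation}
and $\lambda(x)\ge2+\alpha$ for a constant $\alpha\in(0,1)$ depending only on $n$.
\end{enumerate}
\end{theorem}

The condition $q\Delta q=0$ says that all patches which remain visible in the second blow-up lie at a single level.

The anomalous set is $\Sigma_d^a=\{x\in\Sigma_d^+:\lambda(x)<3\}$. Below, a countably $0$-rectifiable set is a countable set, and a countably $k$-rectifiable set with $k<0$ is empty.

\begin{theorem}\label{structure}
Let $u$ solve \eqref{maineq} and let $0\le d\le n-1$.
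\begin{enumerate}
\item The set $\Sigma_d\setminus\Sigma_d^a$ is locally contained in a $d$-dimensional $C^{1,1}$ manifold.
\item The set $\Sigma_d^a$ is relatively open in $\Sigma_d$ and countably $(d-1)$-rectifiable. If $d\le n-2$, each point of $\Sigma_d^a$ has a neighborhood in which $\Sigma_d$ has finite $\HH^{d-1}$ measure.
\item The set $\Sigma_{n-1}$ is locally contained in a $C^{1,\alpha}$ hypersurface. Its points with $\lambda\notin\{3,\infty\}$ form a countably $(n-2)$-rectifiable set. Its points with $\lambda<\infty$ and $2\lambda\notin\Z$ form a countably $(n-3)$-rectifiable set.
\end{enumerate}
\end{theorem}

The dimension $d-1$ in (2) is optimal. For $d\le n-2$ this follows from the examples in \cite[Appendix]{FS}. For $d=n-1$ it follows from cylinders over the planar cusps of frequency $5/2$, see \cite{KN} and \cite[Section~3]{JS}. As far as we know, the published results on $\Sigma_d^a$ for $d\le n-2$ give only the bound on its dimension, even for the classical obstacle problem. Our theorems also prove the conjecture of Jeon and Shahgholian, see Remark~\ref{nosign}. We do not decide whether the number of patches is locally finite when $n\ge3$, nor whether frequencies in $(2,5/2)$ occur.

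Here is the idea of the proof. For harmonic $w$, the function $N$ is the logarithmic derivative of $\sqrt E$ with respect to $\log r$, and its monotonicity is classical. To prove it one may test the equation for the radial derivative $f$, instead of the equation for $w$. This choice suits \eqref{maineq}: on every patch $f=-2p$, whatever the constant, and all the resulting terms can be computed exactly.

The blow-up analysis follows the plan of \cite{FS}, but we have neither a sign nor semiconvexity. We replace them by estimates for tangential derivatives and by the projection identity of \cite{CFLW}. Rectifiability comes from the Reifenberg theorem of Naber and Valtorta \cite{NV}. Controlling flatness by the drop of a frequency is an idea from \cite{DMSV,FoS}. Here the comparison polynomial changes with the center, and we remove it by working in a quotient space.

\section{Preliminaries}

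\subsection{Known results}\label{known}
We use the following facts.
\begin{enumerate}
\item Let $x_j\in\Gamma$ converge in $D$ and let $r_j\to0$. A subsequence of $u_{x_j,r_j}$ converges in $C^1_{\rm loc}(\R^n)$ to a global solution $v$ with bounded Hessian, and $0$ is a free boundary point of $v$. Such a $v$ is a quadratic polynomial or is convex \cite[Proposition~3.17, Theorem~5.2]{PSU}.
\item At a regular point, every blow-up has the form $\frac12((y\cdot\nu)^+)^2$ with $|\nu|=1$ \cite{CSS}.
\item The set $\Sigma$ is closed in $D$, and $x\mapsto A_x$ is continuous on $\Sigma$. Moreover $u_{x,r}-p_x\to0$ in $C^1_{\rm loc}(\R^n)$, uniformly for $x$ in compact subsets of $\Sigma$ \cite{CFLW}.
\end{enumerate}
By (3), $\Lambda$ has density zero at singular points. Also $\Sigma^+$ is closed in $D$, and $\Sigma_d^+$ is relatively open in $\Sigma_d$.

\subsection{The averaged Hessian}
Let $M_x(r)$ be $I/n$ plus the trace-free part of the mean of $D^2u$ over $B_r(x)$. By the divergence theorem, $M_x(r)$ depends continuously on the restriction of $Du_{x,r}$ to $\partial B_1$. It equals $D^2u_{x,r}$ when $u_{x,r}\in\mathcal Q$. The next lemma is the identity for the corrected projection matrix in \cite{CFLW}, in integrated form.

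\begin{lemma}\label{proj}
If $0<r<\rho<\dist(x,\partial D)$, then, with $\theta=z/|z|$,
$$
 M_x(r)-M_x(\rho)=\frac1{|B_1|}\int_{(\Lambda-x)\cap(B_\rho\setminus B_r)}
 \Big(\theta\otimes\theta-\frac In\Big)\frac{dz}{|z|^n}.
$$
\end{lemma}

\begin{proof}
Take $x=0$, and let $\Phi$ be the fundamental solution of $-\Delta$. In a ball $B$ slightly larger than $B_\rho$ we have $u=|z|^2/(2n)+h+\Phi*\chi_{\Lambda\cap B}$, with $h$ harmonic. The mean of $D^2h$ over $B_r$ does not depend on $r$. By Newton's theorem, the $C^{1,1}$ function $\Phi*\chi_{B_r}/|B_r|$ equals $\Phi$ outside $B_r$ and is a radial quadratic polynomial inside. So the last term contributes $\int_{(\Lambda\cap B)\setminus B_r}D^2\Phi$ to $M_0(r)$. Finally, $D^2\Phi(z)=|B_1|^{-1}|z|^{-n}(\theta\otimes\theta-I/n)$.
\end{proof}

\subsection{A rectifiability criterion}

\begin{lemma}\label{reif}
There is $\tau_n>0$ with the following property. Let $Z\subset\R^n$ be a bounded Borel set, let $0\le k<n$, and let $\omega\ge0$ be a Borel function on $Z\times(0,\rho]$. Suppose that for all $x\in Z$ and $r\le\rho$ there is an affine $k$-plane $\Pi$ with
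$$
 \dist(x',\Pi)^2\le r^2\omega(x',r)\qquad\text{for all }x'\in Z\cap B_r(x).
$$
Suppose also that $\int_0^\rho\omega(x,r)\,dr/r\le\tau_n$ for all $x\in Z$. Then $\HH^k(Z)<\infty$ and $Z$ is countably $k$-rectifiable.
\end{lemma}

\begin{proof}
Let $k=0$. If $x,x'\in Z$ and $0<s=|x-x'|<\rho/2$, then $\omega(x,r)+\omega(x',r)\ge1/8$ for $s<r<2s$. This is impossible for small $\tau_n$, so $Z$ is finite.

Let $k\ge1$. For a measure $\nu$, put $\beta(x,t)^2=\inf_\Pi t^{-k-2}\int_{B_t(x)}\dist(\cdot,\Pi)^2\,d\nu$. If $\nu$ is carried by $Z$ and $0\le s_0<s\le\rho$, Fubini's theorem gives
\begin{equation}\label{fubini}
 \int_{B_s(z)}\int_{s_0}^s\beta(x,t)^2\frac{dt}t\,d\nu(x)
 \le\tau_n\,\nu(B_{2s}(z))\sup_{x\in Z,\ s_0<t\le s}\frac{\nu(B_t(x))}{t^k}.
\end{equation}
We use the following case of \cite[Theorem~3.4]{NV}. There are $\delta_n>0$ and $\Theta_n\ge1$ with this property. Let $\nu=\sigma^k\sum_i\delta_{x_i}$, where the balls $B_\sigma(x_i)\subset B_{2r}(z_0)$ are disjoint. If the left side of \eqref{fubini} with $s_0=0$ is at most $\delta_ns^k$ for every $B_s(z)\subset B_{2r}(z_0)$, then $\nu(B_r(z_0))\le\Theta_nr^k$.

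Take points $x_i\in Z$ at mutual distance at least $2\sigma$, and let $\nu=\sigma^k\sum_i\delta_{x_i}$. We claim that $\nu(B_r(z_0))\le\Theta_nr^k$ for all $z_0$ and all $r=2^m\sigma\le\rho/2$. This is clear for $m=0$. If it holds for all smaller $m$, a covering gives $\nu(B_t(z))\le C_n\Theta_nt^k$ for $\sigma\le t\le4r$. Since $\beta(x_i,t)=0$ for $t\le\sigma$, we may use \eqref{fubini} with $s_0=\sigma$. For small $\tau_n$ the quoted theorem applies, and the induction is complete.

Letting $\sigma\to0$ with maximal families of points, we obtain $\HH^k(Z\cap B_r(z))\le C_nr^k$ for $r\le\rho/4$. Now \eqref{fubini}, applied to the restriction of $\HH^k$ to $Z$, shows that $\int_0^1\beta(x,t)^2\,dt/t<\infty$ for $\HH^k$-almost every $x\in Z$. By the theorem of Azzam and Tolsa \cite{AT}, a set of finite $\HH^k$ measure with this property is countably $k$-rectifiable.
\end{proof}

\section{Proofs of the main results}

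\subsection{The monotonicity formulas}

\begin{proof}[Proof of Theorem~\ref{formulas}]
Take $x=0$. We have $\Delta w=-\chi_\Lambda$. The function $f$ is locally Lipschitz and harmonic in $\Omega$, and $f=-2p$ on $\Lambda$. Since $E(r)=\int_{B_1}|D(w(r\,\cdot))|^2$, differentiation and integration by parts give
\begin{equation}\label{first}
 \tfrac12rE'=r^{2-n}\int_{B_r}Dw\cdot Df=H-2Q.
\end{equation}

Let $\eta\in C_c^\infty(D)$. The function $\eta(f+2p)=\eta\,y\cdot Du$ is Lipschitz and vanishes on $\Lambda$. Thus it belongs to $H_0^1(\Omega)$, and
$$
 \int Df\cdot D\big(\eta(f+2p)\big)=0.
$$
Next, $\Delta f=-2\chi_\Lambda-y\cdot D\chi_\Lambda$ in distributions. Testing with the smooth function $\eta p$, we find
$$
 \int Df\cdot D(\eta p)=\int_\Lambda\big((2-n)\eta p-y\cdot D(\eta p)\big)
 =-\int_\Lambda p\,(n\eta+y\cdot D\eta).
$$
Therefore $\int Df\cdot D(\eta f)=2\int_\Lambda p\,(n\eta+y\cdot D\eta)$. Let $\eta$ tend to $\chi_{B_r}$ through radial functions. For almost every $r$,
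$$
 \int_{B_r}|Df|^2-\int_{\partial B_r}f\,\partial_\nu f
 =2n\int_{B_r\cap\Lambda}p-2r\int_{\partial B_r\cap\Lambda}p.
$$
After multiplication by $r^{2-n}$, this reads $R_0-\frac12rH'=4Q-2rQ'$. With $K=H-4Q$ we thus have
\begin{equation}\label{system}
 rK'=2R_0-8Q,\qquad rE'=2K+4Q.
\end{equation}
By \eqref{first}, $R_\kappa=R_0-2\kappa(K+2Q)+\kappa^2E$. Hence
$$
 r(K'-\kappa E')-2\kappa(K-\kappa E)=2R_\kappa+4(\kappa-2)Q.
$$
This is \eqref{weiss}. Taking $\kappa=N(r)$ gives \eqref{almgren}, and \eqref{monneau} is the second identity in \eqref{system}.

Let $0\in\Sigma$. Then $r^{-2}w(r\,\cdot)$ converges in $C^1$ to the harmonic quadratic $h=p_0-p$, and $r^{-4}Q\to0$. Thus
$$
 W_2(0+)=4\int_{\partial B_1}h^2-2\int_{B_1}|Dh|^2=0.
$$
So $W_2\ge0$, which means that $N\ge2$ wherever $E>0$.

Finally let $p\ge0$. Then $Q\ge0$, and $N$ is nondecreasing by \eqref{almgren}. Let $a$ be the least positive eigenvalue of $D^2p$. On $\Lambda$ we have $2ap\le|Dp|^2=|Dw|^2$, so $Q\le E/(2a)$. By \eqref{system},
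\begin{equation}\label{doubling}
 2N\le\frac{rE'}{E}\le2N+\frac2a.
\end{equation}
The upper bound shows that if $E$ is positive at some radius, it is positive at all smaller radii. Positivity at larger radii is obvious. The lower bound gives the last assertion.
\end{proof}

We record three consequences. First, for fixed $r$, the function $N_x(r)$ is continuous in $x\in\Sigma^+$ wherever $E_x(r)>0$. Hence $\lambda$ is upper semicontinuous on $\Sigma^+$.

Second, let $x\in\Sigma^+$ and $2\le\kappa\le\lambda(x)<\infty$, so that $W_\kappa\ge0$. Integrate \eqref{weiss} over $(r/2,r)$ and use that $r^{n-2}R_\kappa$ is nondecreasing. This gives
\begin{equation}\label{homog}
 R_{\kappa,x}(r/2)\le C_n\big(N_x(r)-\kappa\big)E_x(r).
\end{equation}

Third, we can compare nearby singular points.

\begin{lemma}\label{near}
Let $x,x'\in\Sigma^+$, $|x'-x|\le r$ and $\overline B_{5r}(x)\subset D$. Then
$$
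 r^{-1}|A_x(x'-x)|+\|A_{x'}-A_x\|+\eps_{x'}(4r)\le C_n\eps_x(5r).
$$
\end{lemma}

\begin{proof}
Let $\psi(s)^2$ be the mean of $|Du(x'+y)-A_xy|^2$ over $B_s$. By Theorem~\ref{formulas}, with center $x'$ and $p=p_x$, the ratio $\psi(s)/s$ is nondecreasing. Put $b=A_x(x'-x)$. Since $B_{4r}(x')\subset B_{5r}(x)$,
$$
 \big|\psi(s)-|b|\big|\le C_nr\eps_x(5r)\qquad\text{for }s=r\text{ and }s=4r.
$$
As $\psi(r)\le\psi(4r)/4$, both $|b|$ and $\psi(4r)$ are at most $C_nr\eps_x(5r)$. The limit of $\psi(s)/s$ at $0$ is a dimensional multiple of $\|A_{x'}-A_x\|$, which bounds the second term. The triangle inequality then bounds the third.
\end{proof}

\subsection{Blow-ups that change sign}

\begin{proof}[Proof of Theorem~\ref{second}(1)]
Suppose that $A_{x_0}$ has an eigenvalue less than $-\gamma$, where $0<\gamma<1$. Put $\tau=\gamma/(2n)$. Let $m_x(r)$ be the least eigenvalue of $M_x(r)$, and let
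$$
 \phi_x(r)=\sup_{|y|\le1}|Du_{x,r}(y)-M_x(r)y|.
$$
Both functions are continuous in $(x,r)$, and $m_x$ is locally Lipschitz in $r$. Let $\xi$ be a unit eigenvector for $m_x(r)$. By Lemma~\ref{proj}, for almost every $r$,
$$
 rm_x'(r)=\frac1{|B_1|}\int_{\{\theta\in\partial B_1:\ x+r\theta\in\Lambda\}}
 \Big(\frac1n-(\theta\cdot\xi)^2\Big)\,dS.
$$
On the domain of integration we have $|m_x(r)|\,|\theta\cdot\xi|\le\phi_x(r)$. Thus
\begin{equation}\label{eig}
 m_x'(r)\ge0\qquad\text{whenever }m_x(r)\le-\gamma\text{ and }\phi_x(r)\le\tau.
\end{equation}

Choose $r_0$ such that $\phi_{x_0}<\tau$ and $m_{x_0}<-\gamma$ on $(0,r_0]$. Suppose that there are regular points $x_j\to x_0$. Evaluating a half-space blow-up at $\pm\nu$ shows that $\liminf_{r\to0}\phi_{x_j}(r)\ge1/2>\tau$. So for large $j$ there is a largest $r_j<r_0$ with $\phi_{x_j}(r_j)=\tau$. By continuity $r_j\to0$, and by \eqref{eig} we have $m_{x_j}(r_j)\le-\gamma$.

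Along a subsequence, $u_{x_j,r_j}$ converges to a global solution $v$, and $M_{x_j}(r_j)\to M$. Here $\sup_{B_1}|Dv-My|=\tau$, and $\xi\cdot M\xi\le-\gamma$ for some unit vector $\xi$. If $v$ were a polynomial, it would belong to $\mathcal Q$ and we would have $Dv=My$. So $v$ is convex. Since $Dv(0)=0$, this gives $0\le\xi\cdot Dv(\xi)\le-\gamma+\tau<0$, a contradiction.

Hence all free boundary points near $x_0$ are singular. If interior points of $\Lambda$ accumulated at $x_0$, some ball contained in $\Lambda$ would touch $\Gamma$ near $x_0$. At the touching point $\Lambda$ would have positive density, which is impossible. So near $x_0$ we have $\Lambda=\Sigma$. By Lebesgue's density theorem this set has measure zero, and $\Delta u=1$ near $x_0$.
\end{proof}

\subsection{Second blow-ups}
We allow the center to move, since this is needed for the measure estimates.

\begin{proposition}\label{compact}
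Let $x_j\to x_0$, with all these points in $\Sigma_d^+$, and suppose that $\lambda(x_j)\to\lambda=\lambda(x_0)<\infty$. Let $r_j\to0$, $\eps_j=\eps_{x_j}(r_j)$ and $L=\ker A_{x_0}$. A subsequence of
$$
 w_j=(u_{x_j,r_j}-p_{x_j})/\eps_j
$$
converges in $H^1_{\rm loc}(\R^n)$ to a $\lambda$-homogeneous function $q$ with $\int_{B_1}|Dq|^2=1$.
\begin{enumerate}
\item If $d\le n-2$, then $q$ is a harmonic polynomial. If moreover $\lambda=2$, then $D^2q$ maps $L$ into itself and has negative trace on $L$.
\item If $d=n-1$, then the convergence is locally uniform, $q$ solves \eqref{thin}, and $|\partial_eq|$ is subharmonic for every $e\in L$.
\end{enumerate}
\end{proposition}

\begin{proof}
For fixed small $\rho$ we have $N_{x_j}(\rho)\to N_{x_0}(\rho)$. By monotonicity, $N_{x_j}(\ell r_j)\to\lambda$ for every $\ell>0$. The least positive eigenvalue of $A_{x_j}$ stays away from zero, because the rank is constant. So \eqref{doubling} bounds $Dw_j$ in $L^2(B_\ell)$ for every $\ell$.

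Since $\eps_{x_j}$ is nondecreasing, the mean of $|Dw_j|^2$ over $B_s$ is at most $C_ns^2$ for $s\le1$. By Poincar\'e's inequality on dyadic balls and $w_j(0)=0$, the mean of $w_j^2$ over $B_s$ is at most $C_ns^4$. Thus a subsequence converges weakly in $H^1_{\rm loc}$ to some $q$, which satisfies the same two bounds.

Let $f_j=y\cdot Dw_j$. By \eqref{homog}, $D(f_j-\lambda w_j)\to0$ in $L^2_{\rm loc}$. So $y\cdot Dq-\lambda q$ is constant, and the bounds near the origin show that the constant is zero. Hence $q$ is $\lambda$-homogeneous and
\begin{equation}\label{fj}
 f_j-\lambda w_j\to0\qquad\text{in }H^1_{\rm loc}(\R^n).
\end{equation}
Let $\Lambda_j=(\Lambda-x_j)/r_j$, so that $-\Delta w_j=\mu_j:=\chi_{\Lambda_j}/\eps_j$. By Section~\ref{known}(3), each compact set disjoint from $L$ misses $\Lambda_j$ for large $j$. So $q$ is superharmonic, it is harmonic outside $L$, and the convergence is smooth outside $L$.

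\emph{The case $d\le n-2$.} The subspace $L$ has zero capacity, so $q$ is harmonic. Since $Q\ge0$, we have $\int_{\partial B_1}f_j^2\ge N_{x_j}(r_j)$. By \eqref{fj} and the compactness of the trace, $\lambda^2\int_{\partial B_1}q^2\ge\lambda$. Hence
$$
 \int_{B_1}|Dq|^2=\lambda\int_{\partial B_1}q^2\ge1=\int_{B_1}|Dw_j|^2,
$$
and the convergence is strong in $B_1$. The same argument with the radii $\ell r_j$ gives strong convergence in $B_\ell$.

Let $\lambda=2$ and $G=D^2q$. We argue as in \cite[Lemmas~2.11 and 2.12]{FS}. For any symmetric $P\ge0$ of trace one, Theorem~\ref{formulas} gives
$$
 \int_{B_1}|\eps_jDw_j+(A_{x_j}-P)y|^2\ge\int_{B_1}|(A_{x_j}-P)y|^2.
$$
Expanding, dividing by $\eps_j$ and using $\eps_j\to0$, we obtain $\tr(GA_{x_0})\ge\tr(GP)$. So $\tr((tI-G)A_{x_0})\le0$, where $t>0$ is the largest eigenvalue of $G$. Both factors are nonnegative, and therefore $(tI-G)A_{x_0}=0$. Thus $G=tI$ on $L^\perp$. It follows that $G$ preserves $L$, and its trace on $L$ is $-(n-d)t$.

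\emph{The case $d=n-1$.} After rotations that tend to the identity, we may assume $A_{x_j}=e_n\otimes e_n$. Write $y=(y',y_n)$. For $i<n$, the Lipschitz function $\partial_iw_j$ vanishes on $\Lambda_j$ and is harmonic elsewhere. So $|\partial_iw_j|$ is subharmonic and Caccioppoli's inequality holds for $\partial_iw_j$. Hence $\partial_iw_j$ is bounded in $L^\infty_{\rm loc}$ and in $H^1_{\rm loc}$.

We have $\partial_{nn}w_j\le-\sum_{i<n}\partial_{ii}w_j$, and the right side is bounded in $L^2_{\rm loc}$. Integrate this inequality along vertical lines, starting from $y_n=\pm\ell$, where $\partial_nw_j$ is bounded. It follows that
$$
 g_j(y')=\sup_{|s|\le\ell}|\partial_nw_j(y',s)|
$$
is bounded in $L^2(\{|y'|<\ell\})$. In particular,
$$
 \int_{B_\ell\cap\{|y_n|<\sigma\}}|Dw_j|^2\le C\sigma\qquad\text{for all }\sigma>0,
$$
so the convergence is strong in $H^1_{\rm loc}$. Averaging over a horizontal disc of radius $\sigma$, we also obtain, locally,
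$$
 |w_j(y',s)-w_j(y',s')|\le C\sigma+C|s-s'|\sigma^{-(n-1)/2}.
$$
Thus the $w_j$ are equicontinuous and converge locally uniformly.

Finally, on $\Lambda_j$ we have $f_j\mu_j=-y_n^2/\eps_j^2=-|\partial_nw_j|^2$. For $\eta\in C_c^\infty(\R^n)$ this gives
$$
 \int Dw_j\cdot D(\eta f_j)=-\int_{\Lambda_j}\eta\,|\partial_nw_j|^2\longrightarrow0.
$$
By \eqref{fj}, the left side tends to $\lambda\int Dq\cdot D(\eta q)$. Hence $q\Delta q=0$.
\end{proof}

We shall use an elementary property of a nonzero $\lambda$-homogeneous solution $q$ of \eqref{thin}. Its odd part with respect to $L$ is harmonic, so $q$ is even if $\lambda\notin\Z$. Suppose in addition that $q$ depends only on $y_n$ and one tangential variable. On each half of the thin line, $q$ then satisfies a Dirichlet or a Neumann condition. Separation of variables gives $2\lambda\in\Z$. In short,
\begin{equation}\label{planar}
 q\text{ invariant along an $(n-2)$-dimensional subspace of }L
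 \quad\Longrightarrow\quad2\lambda\in\Z.
\end{equation}

\subsection{The frequency gap in the top stratum}
Throughout this subsection $L=\{y_n=0\}$. The first lemma adapts an argument of Savin and Yu \cite[Theorem~4.1]{SY} for the Signorini problem.

\begin{lemma}\label{gap}
There is $\alpha=\alpha(n)\in(0,1)$ such that every limit $q$ in Proposition~\ref{compact}(2) with $\lambda<2+\alpha$ is a harmonic quadratic polynomial.
\end{lemma}

\begin{proof}
Let $\mu=-\Delta q$. For every homogeneous harmonic quadratic $h$, Green's formula gives
\begin{equation}\label{green}
 (\lambda-2)\int_{\partial B_1}qh=-\int_{B_1}h\,d\mu.
\end{equation}
Also $\lambda\int_{\partial B_1}q^2=1$, because $q\Delta q=0$. Take $h=|y|^2-ny_n^2$, which equals $|y|^2$ on $L$. Since $\mu$ is homogeneous, we obtain $\mu(B_1)\le C_n(\lambda-2)$ for $\lambda\le3$. This proves the lemma when $\lambda=2$.

Suppose now that there are such limits $q_j$, possibly coming from different solutions, with degrees $\lambda_j>2$ and $\lambda_j\to2$. Put $\mu_j=-\Delta q_j$. A subsequence converges weakly in $H^1_{\rm loc}$ to a harmonic quadratic $h$ with $\int_{\partial B_1}h^2=1/2$. The functions $|\partial_eq_j|$, $e\in L$, are subharmonic, so the traces of $q_j$ on $L$ are locally uniformly Lipschitz. Hence $q_j\to h$ uniformly on $L\cap B_1$. Since $q_j=0$ on the support of $\mu_j$, \eqref{green} yields
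$$
 (\lambda_j-2)\Big(\frac12+o(1)\Big)=\int_{B_1}(q_j-h)\,d\mu_j=o(\lambda_j-2),
$$
a contradiction.
\end{proof}

In \cite{FS} the remaining value $\lambda=2$ is excluded because $q\ge0$ on $L$. We do not have this inequality, and we use Lemma~\ref{proj} instead.

\begin{lemma}\label{nottwo}
If $x\in\Sigma_{n-1}$, then $\lambda(x)\ne2$.
\end{lemma}

\begin{proof}
Suppose that $x=0$, $A_0=e_n\otimes e_n$ and $\lambda(0)=2$. Write
$$
 \eps(r)=\eps_0(r),\qquad w_r=\frac{u_{0,r}-p_0}{\eps(r)},\qquad
 \mu_r=-\Delta w_r,\qquad S(r)=M_0(r)-A_0.
$$
The matrix $S(r)$ is trace-free and tends to zero. Moreover $\theta=z/|z|$ satisfies $\theta_n\to0$ as $z\to0$ in $\Lambda$. Lemma~\ref{proj} therefore gives, for small $r$,
\begin{gather}
 \int_{\Lambda\cap B_r}\frac{dz}{|z|^n}\le C\,e_n\cdot S(r)e_n,\label{mass}\\
 \|S(r)\|^2=-\frac2{|B_1|}\int_{\Lambda\cap B_r}\theta\cdot S(|z|)\theta\,\frac{dz}{|z|^n}.\label{norm}
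\end{gather}
We shall show that the right side of \eqref{norm} is $o(\|S(r)\|^2)$.

Write $w_r=h_r+v_r$ in $B_4$, with $h_r$ harmonic and $v_r=0$ on $\partial B_4$. By Proposition~\ref{compact} and Lemma~\ref{gap}, $w_r$ is precompact for locally uniform convergence. All its limits $q$ are harmonic quadratics with $\int_{B_1}|Dq|^2=1$. Hence $\mu_r(B_4)\to0$ and $\sup|v_r|\to0$, and so
\begin{equation}\label{energy}
 \int_{B_4}|Dv_r|^2=\int_{B_4}v_r\,d\mu_r=o(\mu_r(B_4)).
\end{equation}

The matrix $S(sr)/\eps(r)$ is the trace-free part of the mean of $D^2w_r$ over $B_s$. By Lemma~\ref{proj}, its oscillation for $1/2\le s\le2$ is at most $C\mu_r(B_2)=o(1)$. Averaging in $s$, we see that it tends to $D^2q$ along any sequence on which $w_r\to q$. Consequently $\|S(r)\|$ is comparable to $\eps(r)$, and
\begin{equation}\label{Dh}
 Dh_r(y)=\frac{S(r|y|)\,y}{\eps(r)}+o(1)\qquad\text{for }\tfrac12\le|y|\le2.
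\end{equation}

Choose $\zeta\in C_c^\infty((\frac12,2))$ with $\zeta\ge0$ and $\sum_{i\in\Z}\zeta(2^is)=1$ for $s>0$. Let
$$
 X(y)=\zeta(|y|)\,|y|^{-n-2}(y',0).
$$
Then $X\cdot Dw_r=0$ on the support of $\mu_r$. By integration by parts and \eqref{energy},
$$
 \int X\cdot Dh_r\,d\mu_r=\int\Delta v_r\,X\cdot Dv_r
 =O\Big(\int_{B_4}|Dv_r|^2\Big)=o(\mu_r(B_4)).
$$
Insert \eqref{Dh}, and use that $y_n=o(1)$ on the support of $\mu_r$ in $B_2$. In the original variables,
$$
 \int_\Lambda\zeta\Big(\frac{|z|}r\Big)\,\theta\cdot S(|z|)\theta\,\frac{dz}{|z|^n}
 =o(\eps(r))\,\frac{|\Lambda\cap B_{4r}|}{r^n}.
$$

Sum this over $r=2^{-i}\rho$, $i\ge0$. Recall that $\eps$ is nondecreasing. By \eqref{mass} and \eqref{doubling}, the sum of the right sides is
$$
 o(\eps(\rho))\int_{\Lambda\cap B_{4\rho}}|z|^{-n}\,dz=o(\eps(\rho)^2).
$$
The sum of the left sides equals the integral in \eqref{norm} at radius $\rho$, plus a contribution from $B_{2\rho}\setminus B_\rho$. That contribution is at most $C\eps(\rho)^2\mu_\rho(B_2)=o(\eps(\rho)^2)$ in absolute value. Thus $\|S(\rho)\|=o(\eps(\rho))$, a contradiction.
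\end{proof}

Theorem~\ref{second}(2) now follows from Proposition~\ref{compact} with $x_j=x$, together with Lemmas~\ref{gap} and \ref{nottwo}.

\subsection{Rectifiability}
Fix $x_0\in\Sigma_d^+$ and write $\lambda_0=\lambda(x_0)$. We assume that
\begin{equation}\label{cases}
 \text{either}\quad d\le n-2\ \text{ and }\ \lambda_0=2,\qquad
 \text{or}\quad d=n-1\ \text{ and }\ \lambda_0\notin\{3,\infty\}.
\end{equation}
Put $k=d-1$ if $2\lambda_0\in\Z$, and $k=n-3$ otherwise. By Proposition~\ref{compact}(1) and \eqref{planar}, $k\ge0$. Define
\begin{gather*}
 Z_\delta=\{x\in\Sigma_d^+\cap B_\delta(x_0):|\lambda(x)-\lambda_0|<\delta\},\\
 \omega(x,r)=N_x(4r)-N_x(2r)+W_{2,x}(4r).
\end{gather*}

\begin{lemma}\label{planes}
There are $\delta_0>0$ and $C_0$ such that for all $x\in Z_{\delta_0}$ and $r\le\delta_0$ there is an affine $k$-plane $\Pi$ with
$$
 \dist(x',\Pi)^2\le C_0r^2\omega(x',r)\qquad\text{for all }x'\in Z_{\delta_0}\cap B_r(x).
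$$
\end{lemma}

\begin{proof}
For small $\delta_0$, the frequencies at the points and radii in question are at most $\lambda_0+1$. The constant $1/a$ in \eqref{doubling} is bounded there as well. Put
$$
 U=u_{x,r},\qquad\eps=\eps_x(r),\qquad\xi=(x'-x)/r,\qquad L_x=\ker A_x.
$$
Apply Lemma~\ref{near} in both directions and use \eqref{doubling}. We find that $\eps_{x'}(sr)$ is comparable to $\eps$ for $2\le s\le4$, and that
\begin{equation}\label{close}
 |A_x\xi|+\|A_{x'}-A_x\|\le C\eps.
\end{equation}

Let $\mathcal P_x$ be the space of polynomials of degree at most two that are constant on $L_x$. Consider the Hilbert spaces
$$
 \mathcal X_1=L^2(B_1)/\R,\qquad\mathcal X_2=L^2(B_1)/(\mathcal P_x+\R U).
$$
Define a linear map $T:\R^n\to\mathcal X_1\oplus\mathcal X_2$ and a vector $g$ by
$$
 Te=\big([\partial_eU],\ [\partial_eU]/\eps\big),\qquad
 g=\big([y\cdot DU-2U],\ [y\cdot DU]/\eps\big).
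$$
Neither $T$ nor $g$ depends on $x'$.

\emph{Step 1: $\|T\xi-g\|^2\le C\omega(x',r)$.} Note that $B_1\subset B_2(\xi)$. By \eqref{homog} at $x'$ with $\kappa=2$,
$$
 \int_{B_1}\big|D\big((y-\xi)\cdot DU-2U\big)\big|^2\le CW_{2,x'}(4r).
$$
Poincar\'e's inequality then gives the estimate in $\mathcal X_1$.

By \eqref{almgren}, there is $s\in(2,4)$ such that, with $\kappa=N_{x'}(sr)$, the function
$$
 F=(y-\xi)\cdot DU-\kappa U+(\kappa-2)p_{x'}(y-\xi)
$$
satisfies
$$
 \int_{B_1}|DF|^2\le C\big(N_{x'}(4r)-N_{x'}(2r)\big)\eps^2.
$$
For $y\in L_x\cap B_1$, \eqref{close} gives
$$
 0\le p_{x'}(y-\xi)\le C|A_{x'}(y-\xi)|^2\le C\eps^2.
$$
So $p_{x'}(\cdot-\xi)$ lies within distance $C\eps^2$ of $\mathcal P_x$. The term $\kappa U$ vanishes in $\mathcal X_2$. Hence the second component of $T\xi-g$ has squared norm at most
$$
 C\big(N_{x'}(4r)-N_{x'}(2r)\big)+C(\kappa-2)^2\eps^2.
$$
The last term is at most $C(N_{x'}(4r)-2)\,\eps_{x'}(4r)^2=CW_{2,x'}(4r)$. This completes Step~1.

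\emph{Step 2: if $\delta_0$ is small, at least $n-k$ singular values of $T$ exceed a fixed $c>0$.} Otherwise there are $x_j\in Z_{1/j}$, $r_j\le1/j$ and subspaces $V_j$ of dimension $k+1$ on which the corresponding maps $T_j$ have norm at most $1/j$. Pass to a subsequence such that $V_j\to V$ and $w_j\to q$ as in Proposition~\ref{compact}. Since $u_{x_j,r_j}\to p_{x_0}$ in $C^1$, the first component of $T_j$ shows that $V\subset L=\ker A_{x_0}$.

The polynomial $p_{x_j}$ and its first derivatives belong to $\mathcal P_{x_j}$. So the norm of the second component of $T_je$ is the distance from $\partial_ew_j$ to $\mathcal P_{x_j}+\R w_j$. In both cases of \eqref{cases} we have $q\notin\mathcal P_{x_0}$, so these finite-dimensional spaces converge. We conclude that
\begin{equation}\label{kernel}
 \partial_eq\in\mathcal P_{x_0}+\R q\qquad\text{for all }e\in V.
\end{equation}

If $\lambda_0=2$, then $\dim V=d$, so $V=L$. Restricting \eqref{kernel} to $L$ and taking odd parts gives $\partial_eq=0$ on $L$ for all $e\in L$. This contradicts Proposition~\ref{compact}(1).

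If $d=n-1$, then $\lambda_0>2$ and $\lambda_0\ne3$. The function $\partial_eq$ is homogeneous of degree $\lambda_0-1\notin\{0,1,2,\lambda_0\}$, so \eqref{kernel} forces $\partial_eq=0$. For $k=n-3$ this contradicts \eqref{planar}. For $k=n-2$ it means that $q$ depends only on $y_n$. Then $q$ is linear on each side of $L$, which is impossible. This completes Step~2.

\emph{Step 3.} Let $Y\subset\R^n$ be spanned by the singular vectors for the $n-k$ largest singular values. Let $\pi$ be the orthogonal projection onto $Y$. The orthogonal projection of $T\xi$ onto $T(Y)$ is $T\pi\xi$. That of $g$ is $Ty_0$ for some $y_0\in Y$. By Steps~1 and 2,
$$
 c^2|\pi\xi-y_0|^2\le\|T\xi-g\|^2\le C\omega(x',r).
$$
So the plane $\Pi=x+ry_0+Y^\perp$ has the required property.
\end{proof}

\begin{proposition}\label{finite}
Under \eqref{cases}, there is $\delta>0$ such that $Z_\delta$ is countably $k$-rectifiable and $\HH^k(Z_\delta)<\infty$.
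\end{proposition}

\begin{proof}
By the monotonicity of $N_x$, and by \eqref{monneau} with $\kappa=2$,
$$
 \int_0^\rho\omega(x,r)\frac{dr}r\le N_x(4\rho)-\lambda(x)+\tfrac12\eps_x(4\rho)^2.
$$
Choose $\rho\le\delta_0$ so that the right side is less than $\tau_n/(2C_0)$ at $x=x_0$. For small $\delta\le\delta_0$ it is then less than $\tau_n/C_0$ on $Z_\delta$. By Lemma~\ref{planes}, we can apply Lemma~\ref{reif} to $Z_\delta$ and $C_0\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $2<\kappa\le3$, and let $K$ be a compact subset of the relatively closed set $\{x\in\Sigma^+:\lambda(x)\ge\kappa\}$. Theorem~\ref{formulas} gives $\eps_x(r)\le Cr^{\kappa-2}$ for $x\in K$ and small $r$. By Lemma~\ref{near},
$$
 |A_x(x'-x)|\le C|x'-x|^{\kappa-1},\qquad
 \|A_{x'}-A_x\|\le C|x'-x|^{\kappa-2}\qquad(x,x'\in K).
$$
Whitney's extension theorem provides $\Psi\in C^{1,\kappa-2}(\R^n;\R^n)$ with $\Psi(x)=0$ and $D\Psi(x)=A_x$ on $K$.

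Let $x_0\in K\cap\Sigma_d$, and let $\pi$ be the orthogonal projection onto the range of $A_{x_0}$. By the implicit function theorem, $\{\pi\Psi=0\}$ is a $d$-dimensional $C^{1,\kappa-2}$ manifold near $x_0$, and it contains $K$. Taking $\kappa=3$ proves (1) near points of $\Sigma_d^+$. Near a point of $\Sigma_d\setminus\Sigma^+$ we may use $\Psi=Du$, which is analytic by Theorem~\ref{second}(1). Taking $\kappa=2+\alpha$ proves the first statement of (3).

The set $\Sigma_d^a$ is relatively open because $\lambda$ is upper semicontinuous. If $d\le n-2$, then $\lambda$ takes values in $\Z\cup\{\infty\}$ on $\Sigma_d^+$. So for $x_0\in\Sigma_d^a$ and small $\delta$ we have $Z_\delta=\Sigma_d\cap B_\delta(x_0)$, and Proposition~\ref{finite} proves (2).

Finally let $d=n-1$. Apply Lindel\"of's theorem to the graph of $\lambda$ in $\R^{n+1}$. It shows that each of the two sets in (3) is covered by countably many of the sets $Z_\delta$ from Proposition~\ref{finite}, centered at its own points. This proves the rest of (3), and with it (2) for $d=n-1$.
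\end{proof}

\begin{remark}\label{nosign}
Let $u\in C^{1,1}_{\rm loc}(D)$ solve the no-sign obstacle problem
$$
 \Delta u=1-\chi_{\{u=0,\ Du=0\}}.
$$
Then $u$ solves \eqref{maineq}, and its singular set is $\Sigma\cap\{u=0\}$ \cite[Remark~3.2]{CFLW}. So Theorems~\ref{second} and \ref{structure} apply to this problem, and in particular to the classical obstacle problem.

Every second blow-up satisfies $\int_{B_1}|Dq|^2=\lambda\int_{\partial B_1}q^2$. By strong convergence, our $\lambda(x)$ therefore equals the limit of the usual Almgren frequency considered in \cite{FS,JS}. Jeon and Shahgholian show in \cite[Section~3]{JS} that their Conjecture~1 on the top stratum follows from the bound $\lambda\ge2+\alpha$. Theorem~\ref{second}(2) supplies this bound, so the conjecture holds. The set $\{x\in\Sigma_{n-1}:\lambda(x)<5/2\}$, for which they predicted Hausdorff dimension at most $n-3$, is in fact countably $(n-3)$-rectifiable.
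\end{remark}

\end{document}
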